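\documentclass[11pt]{article}

\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}

\newenvironment{pf}{\ \\ {\bf Proof: }}{\hfill\mbox{$\diamond$}\medskip}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Non-uniqueness and the regularization threshold for the homogeneous Boltzmann equation with soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the conservation laws and the entropy inequality do not determine the solution of the spatially homogeneous Boltzmann equation. Let $-2<\gamma<-\nu<0$ and $1<p<3/(3+\gamma+\nu)$. We construct a smooth collision kernel, bounded above and below by multiples of $|v-v_*|^{\gamma}\theta^{-1-\nu}$, and a compactly supported density in $L^p$ from which a continuum of $H$-solutions start. Both thresholds are sharp for kernels of this type: the regularization by small jumps gives local uniqueness for rapidly decaying data when $p>3/(3+\gamma+\nu)$, and global uniqueness for every measure of finite energy when $\gamma+\nu>0$. With angular cutoff, we obtain examples of non-uniqueness for every $\gamma\in(-2,0)$.

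\textbf{2020 MSC}. Primary: 35Q20, Secondary: 35A02, 60J76

\textbf{Key words}: Boltzmann equation, soft potentials, $H$-solutions, non-uniqueness, position dependent jump rate.
\end{abstract}

\section{Introduction}

We prove two results which lie on opposite sides of one threshold. The main one says that the spatially homogeneous Boltzmann equation may have many solutions with the same initial density, all of which conserve energy and satisfy the entropy inequality. The other one is a regularization estimate, which shows that the range of parameters in this construction is optimal up to its endpoints.

Since Tanaka [T], the equation has been viewed as describing the law $f_t$ of a jump process with infinitesimal operator
\begin{equation}
L_t\phi(v)=\int_{\R^3}\int_0^{\pi/2}E\left(\phi(v')-\phi(v)\right)B(|v-v_*|,\theta)\,d\theta\,f_t(dv_*), \label{i0}
\end{equation}
where $v'$ is the velocity after a collision of deviation angle $\theta$ with a particle of velocity $v_*$. For soft potentials $B(r,\theta)$ has the size $r^\gamma\theta^{-1-\nu}$ with $\gamma<0$ and $0<\nu<2$. The jump rate thus depends on the position, and in a singular way. Bally and Cl\'ement [B.C] showed that small jumps regularize the law when this dependence is smooth, by balancing an approximation error against a gain at each frequency. The application they announced was the Boltzmann equation, for which regularization of measure data was then obtained in [B.F], [F] and [M.W.Y]. Regularization is also the known way to uniqueness, because by [F.G] a solution is unique among those which have $\sup_w\int|v-w|^\gamma f_t(dv)$ integrable in time. We ask how far this mechanism extends, and what happens beyond it.

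Uniqueness is known for Maxwell molecules ([T], [T.V]), and for data with finite entropy and enough moments when $\gamma+\nu>0$ ([F.M], [F.G], [X]). For very soft potentials, that is $\gamma+\nu<0$, Villani [V] built global solutions, called $H$-solutions, for all data with finite energy and entropy. Uniqueness results in this range require more from the data: see [F.G] for $L^p$ data and [D.G.J] for critical Sobolev spaces. Imbert, Silvestre and Villani [I.S.V] obtained global smooth solutions for bounded and rapidly decaying data, and they recall that the uniqueness of $H$-solutions is an open question. The examples of non-uniqueness that we know are of another nature. In [W] the energy increases, and the recent examples of [O] concern the spatially inhomogeneous hard sphere gas.

We now explain the threshold and the construction. Consider a cluster of particles with diameter $\ep$ and mass $\ep^a$. Grazing collisions with distant particles disperse it at the rate $\ep^{-\nu}$, while its own particles collide at the rate $\ep^{a+\gamma}$. The two rates agree when $a$ is equal to
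$$
a_c=|\gamma|-\nu .
$$
For $a>a_c$ we prove that dispersion wins, for every measure solution. For $a<a_c$ the clusters live long enough to send information from arbitrarily small scales up to scale one. We make them do so by embedding in the Boltzmann equation the system
\begin{equation}
\dot x_k=-\Lambda^kx_kx_{k+1},\qquad x_k(0)=1,\qquad k\geq1, \label{i1}
\end{equation}
with $\Lambda$ large. If $x_{k+2}$ stays close to $1$ then $x_{k+1}$ dies quickly, so that $x_k$ stays close to $1$. Hence there is a solution in which the even coordinates survive and another in which the odd ones do. A chain of this kind was used by Norris [N] for the coagulation equation, where the rate may be prescribed for each pair of sizes. Designing an interaction so as to run a chosen circuit across scales is also the idea of Tao's work [Tao] on an averaged Navier--Stokes equation.

In our case the collision rule is imposed, and the rate depends only on $|v-v_*|$ and $\theta$. We place clusters at a geometric sequence of points, and we take a kernel which is large only for small angles and for $r$ near the distance between two consecutive clusters. Then $x_k$ is the fraction of the cluster $k$ which remains at the right distance from the cluster $k-1$. The difficulty is that each collision moves both partners, while (\ref{i1}) requires an action in one direction, from the light clusters to the heavy ones. We suppress the reaction by alternating the masses and the angles of the chain.

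Our kernels have the usual product form, the usual upper and lower bounds, and the bounds $|\partial_r^jB|\leq C_jr^{-j}B$. They may also be taken to be an inverse power law kernel plus a kernel with angular cutoff. They are not pure powers of $r$, and for pure powers the uniqueness of $H$-solutions remains open. Our result shows that it cannot follow from the conservation laws, the entropy inequality and bounds of the above type. We do not treat $\gamma\leq-2$, nor the endpoint $a=a_c$.

Section 2 collects general facts on the collision operator. Section 3 contains the main results, Theorems \ref{nonuniq} and \ref{uniq}, and reduces them to Propositions \ref{gate} and \ref{diss}. These two propositions are proved in Section 4.

\section{The collision operator}
\subsection{Notations-weak solutions}

We always assume $-2<\gamma<0$ and $0<\nu<2$. We write $\jb{v}=(1+|v|^2)^{1/2}$, and $\cB(w,\rho)$ is the ball of center $w$ and radius $\rho$. For $v\neq v_*$ in $\R^3$ and $\theta\in(0,\pi/2]$ we put $r=|v-v_*|$ and
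\begin{equation}
v'=v-\sin^2\tfrac\theta2\,(v-v_*)+r\sin\tfrac\theta2\cos\tfrac\theta2\;\omega,\qquad v_*'=v+v_*-v', \label{coll}
\end{equation}
where $\omega$ is uniformly distributed on the unit circle orthogonal to $v-v_*$. The average over $\omega$ is denoted by $E$. The point $v'$ lies on the sphere of diameter $[v,v_*]$, and $|v'-v|=r\sin(\theta/2)$. The surface measure of this sphere is a constant multiple of $r^2\sin\theta\,d\theta\,d\omega$. As usual, the restriction to $\theta\leq\pi/2$ is obtained by exchanging $v'$ and $v'_*$.

A kernel is a measurable function $B(r,\theta)\geq0$; the Jacobian $\sin\theta$ is included in it. We define
$$
\cA_B\phi(v,v_*)=\int_0^{\pi/2}E\left(\phi(v')-\phi(v)\right)B(r,\theta)d\theta,
$$
$$
\cS_B\phi(v,v_*)=\tfrac12\left(\cA_B\phi(v,v_*)+\cA_B\phi(v_*,v)\right),
$$
both being $0$ when $v=v_*$. We consider the equation under the following hypothesis.

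\textbf{H0.} There is a constant $C$ such that $B(r,\theta)\leq Cr^\gamma\theta^{-1-\nu}$.

A \emph{weak solution} is a weakly continuous family $(f_t)_{t\geq0}$ of finite positive measures, with locally bounded second moments, such that
\begin{equation}
\int\phi\,df_t=\int\phi\,df_0+\int_0^t\iint\cS_B\phi\;df_s\,df_s\,ds,\qquad\phi\in C_b^2(\R^3). \label{boltz}
\end{equation}
It is an \emph{$H$-solution} if, in addition, each $f_t$ has a density and
$$
H(f_t)+\int_0^tD_B(f_s)ds\leq H(f_0)<\infty .
$$
Here $H(f)=\int f\ln f$ and, with $F=f(v)f(v_*)$ and $F'=f(v')f(v'_*)$,
$$
D_B(f)=\frac14\iiint E\left((F'-F)\ln\frac{F'}{F}\right)B(r,\theta)\,d\theta\,dv\,dv_* .
$$
Multiplying the kernel or the initial datum by a positive constant amounts to a change of the time unit.

\subsection{Estimations of $\cA_B$ and $\cS_B$}

\begin{lem}\label{point}
i) For $\phi\in C^2$,
$$
|\cS_B\phi(v,v_*)|\leq Cr^2\sup_{\cB(v,r)}|D^2\phi|\int_0^{\pi/2}\theta^2B(r,\theta)d\theta .
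$$
Suppose now that $|D^j\phi(x)|\leq\jb{x}^{-4-j}$ for $j=0,1,2$.

ii) If $B(r,\theta)\leq A(r)\theta^{-1-\nu}$, then
$$
|\cA_B\phi(v,v_*)|\leq CA(r)\jb{v}^{-2}\left(1+r/\jb{v}\right)^\nu .
$$

iii) If $B(r,\theta)\leq r^\gamma\theta^{-1-\nu}$ and $\gamma+\nu<0$, then $|\cS_B\phi(v,v_*)|\leq C\jb{v}^{\gamma+\nu}\jb{v_*}^{\gamma+\nu}$.
\end{lem}

\begin{pf}
i) We expand $\phi$ at $v$ and at $v_*$. Since $E\omega=0$, the first order terms add up to $-\sin^2(\theta/2)(v-v_*)\cdot(\nabla\phi(v)-\nabla\phi(v_*))$. This quantity and the remainders are bounded by $Cr^2\theta^2\sup|D^2\phi|$.

ii) We may take $A=1$. Let $d=\jb v$. For the angles such that $r\sin(\theta/2)\leq d/2$, Taylor's formula gives
$$
|E(\phi(v')-\phi(v))|\leq C\theta^2(rd^{-5}+r^2d^{-6}),
$$
so they contribute at most $Cd^{-4}(1+r/d)^\nu$. The other angles satisfy $\theta\geq d/r$. For them the term $\phi(v)$ contributes at most $Cd^{-4}(r/d)^\nu$. Moreover $\theta^{-1-\nu}d\theta\,d\omega$ is bounded there by $C(r/d)^{\nu}d^{-2}$ times the surface measure. The integral of $\jb{x}^{-4}$ over any sphere is bounded by a universal constant, so $\phi(v')$ contributes at most $Cd^{-2}(r/d)^\nu$.

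iii) Let $R=\max(\jb v,\jb{v_*})$. If $r\leq R/2$, then i) gives the bound $Cr^{\gamma+2}R^{-6}\leq C\jb v^{-2}\jb{v_*}^{-2}$. If $r>R/2$, then ii) gives $|\cA_B\phi(v,v_*)|\leq CR^{\gamma+\nu}\jb v^{-2}$, and likewise with $v$ and $v_*$ exchanged. We conclude because $-2<\gamma+\nu<0$.
\end{pf}

\begin{lem}\label{moments}
Assume \textbf{H0}. Every weak solution conserves mass, momentum and energy, and satisfies
\begin{equation}
\left|\int\phi\,df_t-\int\phi\,df_s\right|\leq C\|D^2\phi\|_\infty|t-s|, \label{equi}
\end{equation}
where $C$ depends on $f$ only through its mass and energy. For $m\geq2$, the moment $M_m(t)=\int\jb v^mdf_t$ is bounded on $[0,1]$ in terms of $M_m(0)$.
\end{lem}

\begin{pf}
By Lemma \ref{point} i), $|\cS_B\phi|\leq Cr^{\gamma+2}\|D^2\phi\|_\infty$, which gives (\ref{equi}). By truncation and dominated convergence, (\ref{boltz}) extends to the functions with bounded Hessian, and the conservation laws follow. The same truncation applied to $\jb v^m$ gives $M_m(t)\leq M_m(0)+C\int_0^tM_{m+\gamma}(s)ds$. We conclude by induction, since $\gamma<0$.
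\end{pf}

\subsection{Approximation by bounded kernels}

For $\rho>0$ let $B^\rho=B1_{\{r\geq\rho,\;\theta\geq\rho\}}$. The total rate $\int B^\rho d\theta$ is bounded. Let $f_0$ be a density with finite mass, energy and entropy. It is classical (see [A], [V]) that the equation with kernel $B^\rho$ has a unique solution $f^\rho\in C([0,\infty),L^1)$, and that it is an $H$-solution. The next lemma is the usual existence proof.

\begin{lem}\label{approx}
Assume \textbf{H0}. For each $t$, the map $\rho\mapsto f^\rho_t$ is continuous from $(0,\infty)$ to $L^1$. Every sequence $\rho\to0$ has a subsequence along which $f_t^\rho\to f_t$ weakly in $L^1$ for all $t$, where $f$ is an $H$-solution for the kernel $B$.
\end{lem}

\begin{pf}
For $\rho'$ near $\rho$, Gronwall's lemma bounds $\|f^\rho_t-f^{\rho'}_t\|_{L^1}$ by a constant times
$$
\int_0^t\iiint|B^\rho-B^{\rho'}|\,d\theta\,df^\rho_s\,df^\rho_s\,ds,
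$$
which tends to $0$ as $\rho'\to\rho$.

The bounds on mass, energy and entropy make the family $f_t^\rho\otimes f_t^\rho$ weakly relatively compact in $L^1(\R^6)$. Using (\ref{equi}), we find a subsequence along which it converges weakly to a product $f_t\otimes f_t$ for every $t$. We have $|\cS_B\phi|\leq Cr^{\gamma+2}$, with $0<\gamma+2<2$, and
$$
|\cS_B\phi-\cS_{B^\rho}\phi|\leq C(\rho^{\gamma+2}+\rho^{2-\nu}r^{\gamma+2}),
$$
so we may pass to the limit in (\ref{boltz}). Finally $H$ is convex and lower semicontinuous, and so is $D_{B^{\rho_0}}$ as a function of $f\otimes f$. By Fatou's lemma $f$ satisfies the entropy inequality with $D_{B^{\rho_0}}$, and we let $\rho_0\to0$.
\end{pf}

\section{The Boltzmann equation with soft potentials}
\subsection{Notations and hypotheses}

The two theorems will be compared in the following class of kernels.

\textbf{Hypothesis 3.1.} We have $B(r,\theta)=\Phi(r)\beta(\theta)$, where $\Phi$ is smooth on $(0,\infty)$ and, for some positive constants,
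$$
\Phi(r)\geq cr^\gamma,\qquad|\Phi^{(j)}(r)|\leq C_jr^{\gamma-j}\quad(j\geq0),\qquad c\theta^{-1-\nu}\leq\beta(\theta)\leq C\theta^{-1-\nu}.
$$
A repulsive force proportional to the power $-q$ of the distance gives such a kernel, with $\Phi(r)=r^\gamma$, $\gamma=(q-5)/(q-1)$ and $\nu=2/(q-1)$.

We measure the concentration of the initial datum by an exponent $a\geq0$.

\textbf{Hypothesis 3.2$(a)$.} There is a constant $C$ such that $f_0(\cB(w,\rho))\leq C\rho^a$ for all $w$ and $\rho$.

Every finite measure satisfies it with $a=0$, and a density in $L^p$ satisfies it with $a=3(1-1/p)$. The value $a_c=|\gamma|-\nu$ corresponds to $p_c=3/(3+\gamma+\nu)$.

\subsection{Main results and examples}

\begin{theo}\label{nonuniq}
Let $-2<\gamma<-\nu<0$ and $0<a<a_c$. There exist

-- a kernel $B^\sharp=\Psi(r)\beta^\sharp(\theta)$, where $r^{-\gamma}\Psi(r)$ is a smooth periodic function of $\ln r$ and $\beta^\sharp\in C_c^\infty(0,\pi/2)$,

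-- a compactly supported probability density $f_0$, smooth on $\R^3\setminus\{0\}$, such that $f_0(v)\leq C|v|^{a-3}$,

-- a constant $c_0>0$,

\noindent such that the following holds for every kernel satisfying
\begin{equation}
B^\sharp\leq B\leq B^\sharp+c_0r^\gamma\theta^{-1-\nu}. \label{class}
\end{equation}

{\bf a)} There is a continuum of distinct $H$-solutions with initial datum $f_0$. Each of them conserves mass, momentum and energy, and is the limit of $f^\rho$ along some sequence $\rho\to0$.

{\bf b)} Two of these solutions differ along a sequence of times which tends to $0$.
\end{theo}

The density $f_0$ satisfies Hypothesis 3.2$(a)$ and belongs to $L^p$ for $p<3/(3-a)$. So it has finite entropy, and every $p<p_c$ is reached.

\begin{theo}\label{uniq}
Assume Hypothesis 3.1 with $-2<\gamma<0$. Let $f_0$ be a probability measure with finite energy which is not a Dirac mass, and which satisfies Hypothesis 3.2$(a)$ for some $a\in[0,|\gamma|)$ with $a>a_c$. If $\gamma+\nu<0$, assume also that all the moments of $f_0$ are finite.

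{\bf a)} Let $|\gamma|<b<2$ and $|\gamma|-a<\nu'<\nu$. There exist $\tau>0$ and $C$ such that every weak solution starting from $f_0$ satisfies
\begin{equation}
f_t(\cB(w,\ep))\leq C\ep^b(\ep^{\nu'}+t)^{-(b-a)/\nu'},\qquad w\in\R^3,\quad\ep\leq1,\quad t\leq\tau. \label{morrey}
\end{equation}
A weak solution exists, and any two of them coincide on $[0,\tau]$.

{\bf b)} If $\gamma+\nu>0$, exactly one weak solution starts from each probability measure with finite energy.
\end{theo}

No entropy condition is imposed on the solutions in Theorem \ref{uniq}. We now give three families of kernels to which Theorem \ref{nonuniq} applies.

\textbf{Example 1.} For $\eta>0$ small enough, the kernel
$$
B=(\Psi(r)+\eta r^\gamma)(\beta^\sharp(\theta)+\eta\theta^{-1-\nu})
$$
satisfies both (\ref{class}) and Hypothesis 3.1. So the thresholds $\gamma+\nu=0$, $a=a_c$ and $p=p_c$ are sharp in this class.

\textbf{Example 2.} Let $B_q$ be the kernel of an inverse power force with $7/3<q<3$. By a change of the time unit, non-uniqueness holds for $B_q+AB^\sharp$ when $A$ is large. This kernel is comparable to $B_q$ and is equal to $B_q$ for small $\theta$.

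\textbf{Example 3.} Let $\gamma\in(-2,0)$ and $1<p<3/(3+\gamma)$. We choose $\nu$ so small that $p<p_c$, and $B=(\Psi(r)+\eta r^\gamma)(\beta^\sharp(\theta)+\eta\sin\theta)$. The cross section $B/\sin\theta$ lies between two positive multiples of $r^\gamma$. So uniqueness for $L^p$ data also fails under Grad's cutoff.

\subsection{The kernel and the initial law}

We fix $\gamma,\nu,a$ as in Theorem \ref{nonuniq}, and $\lambda\in(0,1/4]$ such that
$$
\Lambda:=\lambda^{a+\gamma}\geq40 .
$$
There are two further parameters $\sigma,h\in(0,1/8]$. We will first choose $\sigma$ small, and then $h$ small depending on $\sigma$.

For $k\in\mathbb Z$, let $e_k$ be the unit vector of the plane $\R^2\times\{0\}$ whose polar angle is
$$
0,\quad\sigma,\quad\pi/2,\quad\pi/2-\sigma\qquad\mbox{when }k\equiv0,1,2,3\pmod4 .
$$
The angle between $e_{k-1}$ and $e_k$ is $\sigma$ for $k$ odd and $\pi/2-\sigma$ for $k$ even. The clusters will sit at the points
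$$
P_k=\sum_{j\geq k}\lambda^je_j,\qquad\mbox{so that}\qquad P_k-P_{k+1}=\lambda^ke_k .
$$
We put $P_\infty=0$. All the products $e_i\cdot e_j$ are non-negative, so $\lambda^k<|P_k-P_j|<\lambda^{k-1}$ when $k+2\leq j\leq\infty$. Consequently, for $k\in\mathbb Z$ and $j\in\mathbb Z\cup\{\infty\}$,
\begin{equation}
|P_k-P_j|\mbox{ is an integer power of $\lambda$ only if }j=k\pm1. \label{nonres}
\end{equation}
We define masses $m_k$, widths $\ell_k$ and rates $\kappa_k$ by
$$
(m_k,\ell_k)=\left\{\begin{array}{ll}(\lambda^{ka},\ \sigma^{3/2}\lambda^k)&\mbox{for $k$ even},\\(\sigma^{1/2}\lambda^{ka},\ \sigma^{1/2}\lambda^k)&\mbox{for $k$ odd},\end{array}\right.\qquad\kappa_k=\frac{\Lambda^k}{m_{k+1}} .
$$
Let $\chi$ be a smooth even function with $1_{[-1,1]}\leq\chi\leq1_{[-2,2]}$, and let $\beta_1$ be a smooth probability density supported in $[1,2]$. We set
$$
\Psi_h(r)=\sum_{k\in\mathbb Z}\kappa_k\,\chi\left(\frac{r-\lambda^k}{h\ell_k}\right),\qquad\beta_h(\theta)=\frac1h\beta_1\left(\frac\theta h\right).
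$$
The terms of the sum have disjoint supports and $\Psi_h(\lambda^2r)=\lambda^{2\gamma}\Psi_h(r)$. With constants which do not depend on $h$,
\begin{equation}
\Psi_h(r)\leq Cr^\gamma,\qquad\beta_h(\theta)\leq Ch^\nu\theta^{-1-\nu},\qquad\int\theta^2\beta_h(\theta)d\theta\leq4h^2 . \label{size}
\end{equation}
Finally we fix a smooth radial probability density $\varphi$ supported in the unit ball, and we put $\varphi_s=s^{-3}\varphi(\cdot/s)$.

For integers $L\geq0$ and $n\geq1$, we call \emph{$(h,L,n)$-solution} any weak solution whose initial datum and kernel have the form
\begin{equation}
f_0(v)=\sum_{k\geq-L}m_k\varphi_{h^2\lambda^k}(v-P_k), \label{datum}
\end{equation}
\begin{equation}
B=\Psi_h(r)\beta_h(\theta)1_{\{r\geq2\lambda^n\}}+B^\flat,\qquad0\leq B^\flat\leq h^3r^\gamma\theta^{-1-\nu}. \label{kernel}
\end{equation}
The indicator function removes exactly the terms $k\geq n$ of $\Psi_h$. We observe the cluster $k\geq1$ at the time $t_k=\Lambda^{2-k}$, through the quantity
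$$
X_k(f)=\frac1{m_k}\int\chi\left(\frac{4|v-P_k|}{\lambda^k}\right)\chi\left(\frac{(v-P_k)\cdot e_{k-1}}{h\ell_{k-1}}\right)f_{t_k}(dv).
$$

\begin{prop}\label{gate}
There exist $\sigma$ and $h$ such that, for all $L$ and $n$, every $(h,L,n)$-solution has the following properties.

i) $X_n(f)\geq3/4$.

ii) If $1\leq k\leq n-2$ and $X_{k+2}(f)\geq1/2$, then $X_{k+1}(f)\leq1/4$ and $X_k(f)\geq3/4$.
\end{prop}

The proof occupies Sections 4.1 to 4.3.

\subsection{Proof of Theorem \ref{nonuniq}}

We take $\sigma$ and $h$ from Proposition \ref{gate}, $B^\sharp=\Psi_h\beta_h$, $c_0=h^3$, and $f_0$ given by (\ref{datum}) with $L=0$. Since $\lambda^k\leq|P_k|\leq2\lambda^k$, we have $f_0(v)\leq C|v|^{a-3}$. The mass of $f_0$ may be normalized at the end by a change of the time unit.

Let $B$ satisfy (\ref{class}), and let $\rho_n=2\lambda^n$. As soon as $\rho_n\leq h$, the approximation $f^{\rho_n}$ is an $(h,0,n)$-solution. Proposition \ref{gate} and a downward induction give, for $2\leq k\leq n$,
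\begin{equation}
X_k(f^{\rho_n})\geq\tfrac34\quad\mbox{if $n-k$ is even},\qquad X_k(f^{\rho_n})\leq\tfrac14\quad\mbox{if $n-k$ is odd}. \label{parity}
\end{equation}
By Lemma \ref{approx}, a subsequence of even $n$ and a subsequence of odd $n$ produce two $H$-solutions starting from $f_0$. The functionals $X_k$ pass to the weak limit, so these solutions differ at every time $t_k$ with $k\geq2$. This proves b).

The function $\rho\mapsto X_2(f^\rho)$ is continuous. By (\ref{parity}), it takes each value $c\in[1/4,3/4]$ along some sequence $\rho\to0$. Lemma \ref{approx} then gives an $H$-solution with $X_2(f)=c$, and this proves a). \hfill$\diamond$

\subsection{Proof of Theorem \ref{uniq}}

Let $G(x)=\jb x^{-4}$. For a probability measure $f$ we define
$$
G_{w,\ep}(v)=G\left(\frac{v-w}\ep\right),\qquad u(w,\ep)=\int G_{w,\ep}\,df,
$$
so that $f(\cB(w,\ep))\leq4u(w,\ep)$. We say that $f$ is \emph{$\eta$-spread} if
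$$
f(\{v_*:|v_*|\leq1/\eta,\ |v_*-w|\geq\eta\})\geq\eta\qquad\mbox{for all }w\in\R^3.
$$
The next proposition, which is proved in Section 4.4, says that $u$ decreases fast at a point and a scale of maximal concentration.

\begin{prop}\label{diss}
Let $B,a,b,\nu'$ be as in Theorem \ref{uniq}. Let $f$ be an $\eta$-spread probability measure with finite energy, and with finite moments of all orders if $\gamma+\nu<0$. Suppose that $U:=u(w,\ep)\geq\eta\ep^b$ and that
\begin{equation}
u(x,\rho)\leq\min\left(U(\rho/\ep)^b,N\rho^a\right)\qquad\mbox{for all }x\in\R^3,\ \rho\in[\ep,1]. \label{touch}
\end{equation}
Then
$$
\iint\cS_BG_{w,\ep}\,df\,df\leq-\frac3{\nu'}\ep^{-\nu'}U
$$
provided that $\ep\leq\ep_1$. Here $\ep_1\in(0,1)$ depends only on $B,a,b,\nu',\eta,N$ and on bounds for the above moments.
\end{prop}

\textbf{Regularization.} Since $f_0$ is not a Dirac mass, it charges two smooth bump functions with disjoint compact supports. By (\ref{equi}), $f_t$ is therefore $\eta$-spread on an interval $[0,\tau]$, with $\tau\leq1$ and $\eta\leq2^{-2/\nu'}$. Its moments are controlled by Lemma \ref{moments}. Let $u_t$ be the function associated to $f_t$, and let
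$$
\Gamma(t,\ep)=\ep^b(\ep^{\nu'}+t)^{-(b-a)/\nu'} .
$$
By Hypothesis 3.2$(a)$ there is $N\geq1$ such that $u_0(w,\ep)\leq\frac N2\ep^a=\frac N2\Gamma(0,\ep)$. Using (\ref{equi}) we reduce $\tau$ so that $u_t<N\Gamma$ for $t\leq\tau$ and $\ep\in[\ep_1,1]$.

Fix $\ep_0\in(0,\ep_1)$, and suppose that the inequality $u_t(w,\ep)<N\Gamma(t,\ep)$ fails somewhere in $[0,\tau]\times\R^3\times[\ep_0,1]$. The function $u_t$ tends to $0$ uniformly as $|w|\to\infty$. So there is a first time $t>0$ at which equality holds, at a point $(w,\ep)$ with $\ep<\ep_1$. For $\rho\geq\ep$ we have
$$
\Gamma(t,\rho)\leq\min((\rho/\ep)^b\Gamma(t,\ep),\rho^a),\qquad\Gamma(t,\ep)\geq\eta\ep^b,
$$
so Proposition \ref{diss} applies. The function $\cS_BG_{w,\ep}$ is continuous and bounded by $C_\ep r^{\gamma+2}$, so $u$ is $C^1$ in time, and we get $\partial_tu_t(w,\ep)\leq-3\ep^{-\nu'}U/\nu'$. But at a first contact
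$$
\partial_tu_t(w,\ep)\geq N\partial_t\Gamma(t,\ep)\geq-2\ep^{-\nu'}U/\nu'.
$$
This contradiction proves (\ref{morrey}), since $\ep_0$ is arbitrary. Summing over dyadic radii and using $a<|\gamma|<b$, we obtain
\begin{equation}
J(f_t):=\sup_w\int|v-w|^\gamma f_t(dv)\leq Ct^{-(|\gamma|-a)/\nu'}, \label{J}
\end{equation}
which is integrable on $[0,\tau]$.

\textbf{Uniqueness.} We use the stability theorem of Fournier and Gu\'erin [F.G]. Let $f$ and $g$ be weak solutions of mass one such that $J(f_t)+J(g_t)$ is integrable on $[0,\tau]$, and assume that every $g_t$ has a density. Then, for the quadratic Wasserstein distance,
\begin{equation}
W_2(f_t,g_t)\leq W_2(f_0,g_0)\exp\left(C\int_0^t(J(f_s)+J(g_s))ds\right),\qquad t\leq\tau. \label{FG}
\end{equation}
Their condition on $\beta$ follows from the two-sided bound of Hypothesis 3.1, by [F.G, Lemma 1.1]. Their conditions on $\Phi$ follow from $cx^\gamma\leq\Phi(x)\leq Cx^\gamma$ and $x|\Phi(x)-\Phi(y)|\leq Cx^\gamma(y-x)$ for $x\leq y$.

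Let $g^j$ be an $H$-solution starting from $f_0*\varphi_{1/j}$, given by Lemma \ref{approx}. By (\ref{equi}) and the energy bound, this sequence has a weak limit point, which is a weak solution starting from $f_0$. All the constants of the previous step are uniform for $j$ large, so (\ref{J}) holds for $g^j$ uniformly on a common interval $[0,\tau]$. By (\ref{FG}), every weak solution starting from $f_0$ is the limit of $g^j$ on this interval. This proves a).

If $\gamma+\nu>0$ we may take $a=0$. By the conservation laws, a solution is a Dirac mass either never or always, and in the second case it is constant. In the first case a) applies from any initial time. By weak continuity this proves b). \hfill$\diamond$

\section{Localization-Limit system-Dissipation}

\subsection{Localization}

In Sections 4.1 and 4.2 the parameter $\sigma$ is fixed. The constants may depend on it, but they do not depend on $h$, $L$, $n$ or $B^\flat$. We work on the time interval $[0,t_1]=[0,\Lambda]$.

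\begin{lem}\label{local}
For $h$ small enough, every $(h,L,n)$-solution satisfies
\begin{equation}
f_t(\cB(0,R))\leq CR^a,\qquad R\geq1,\quad t\leq\Lambda . \label{growth}
\end{equation}
Moreover $|\int\phi\,df_t-\int\phi\,df_0|\leq C_\phi h^\nu$ for $\phi\in C_c^2$ and $t\leq\Lambda$.
\end{lem}

\begin{pf}
Let $Z(t)=\sup_{R\geq1}R^{-a}\int G_{0,R}\,df_t$. This function is continuous by (\ref{equi}), and $Z(0)\leq C$ by (\ref{datum}). Since $a+\gamma+\nu<0$, a dyadic decomposition gives
\begin{equation}
\int\jb{v/R}^{\gamma+\nu}f_t(dv)\leq CZ(t)R^a,\qquad R\geq1. \label{tail}
\end{equation}
It is here that we need $a<a_c$. By (\ref{size}) we have $B\leq Ch^\nu r^\gamma\theta^{-1-\nu}$. So Lemma \ref{point} iii), after a dilation by $R$, gives
$$
|\cS_BG_{0,R}(v,v_*)|\leq Ch^\nu R^\gamma\jb{v/R}^{\gamma+\nu}\jb{v_*/R}^{\gamma+\nu}.
$$
As $R^{a+\gamma}\leq1$, we deduce that $Z(t)\leq C+Ch^\nu\int_0^tZ(s)^2ds$. For $h$ small this bounds $Z$ on $[0,\Lambda]$. The last assertion follows from Lemma \ref{point} iii) and (\ref{tail}) with $R=1$.
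\end{pf}

\subsection{The limit system}

The clusters do not move at scale one, so we look at them at scale $h$. For $k\geq0$, let $\mu_k^h(t)$ be the image of $m_k^{-1}f_t$ under the map $v\mapsto(v-P_k)/h$. We introduce the random vectors
$$
\xi_k=\tfrac12\lambda^k\vartheta\,\omega_k,
$$
where $\vartheta$ has density $\beta_1$, and $\omega_k$ is independent of $\vartheta$ and uniform on the unit circle orthogonal to $e_k$.

\begin{lem}\label{limit}
Consider a sequence of $(h,L,n)$-solutions with $h\to0$. Along a subsequence, $n$ has a limit $n_\infty\leq\infty$ and, for all $k\geq0$ and $t\leq\Lambda$, $\mu_k^h(t)$ converges vaguely to a probability measure $\mu_k(t)$, with $\mu_k(0)=\delta_0$. For $k\geq1$,
\begin{equation}
X_k(f)\longrightarrow\int\chi(y\cdot e_{k-1}/\ell_{k-1})\,\mu_k(t_k,dy), \label{Xlim}
\end{equation}
and for every bounded Borel function $\psi$ we have, in integrated form,
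\begin{equation}
\frac d{dt}\int\psi\,d\mu_k=\int\Big(\alpha_k^+(y)E\big(\psi(y+\xi_k)-\psi(y)\big)+\alpha_k^-(y)E\big(\psi(y+\xi_{k-1})-\psi(y)\big)\Big)\mu_k(dy). \label{flat}
\end{equation}
The rates depend on time and are given by
\begin{eqnarray*}
\alpha_k^+(y)&=&1_{\{k<n_\infty\}}\,\Lambda^k\int\chi\big((y-y_*)\cdot e_k/\ell_k\big)\mu_{k+1}(dy_*),\\
\alpha_k^-(y)&=&1_{\{k-1<n_\infty\}}\,\Lambda^{k-1}\frac{m_{k-1}}{m_k}\int\chi\big((y-y_*)\cdot e_{k-1}/\ell_{k-1}\big)\mu_{k-1}(dy_*).
\end{eqnarray*}
\end{lem}

\begin{pf}
We may assume that $L\to L_\infty\leq\infty$ and $n\to n_\infty$. By Lemma \ref{local}, for each $t\leq\Lambda$,
\begin{equation}
f_t\longrightarrow\sum_{j\geq-L_\infty}m_j\delta_{P_j}\qquad\mbox{vaguely}. \label{atoms}
\end{equation}
In particular $\limsup\mu_k^h(t)(K)\leq1$ for every compact set $K$.

\textbf{Step 1: three bounds.} We fix $k\geq0$ and $\psi\in C_c^\infty$, and we put $\phi(v)=\psi((v-P_k)/h)$. For $h$ small, $\phi$ is supported in $\cB(0,3)$. Let $B^*$ be the first term in (\ref{kernel}). By Lemma \ref{point} iii) and (\ref{tail}),
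\begin{equation}
\iint|\cS_{B^\flat}\phi|\,df_t\,df_t\leq C_\psi h^3h^{-2}. \label{b1}
\end{equation}
By Lemma \ref{point} i) and (\ref{size}), $|\cS_{B^*}\phi|\leq C\|D^2\psi\|_\infty r^{\gamma+2}$. Moreover $\cA_{B^*}\phi(v,v_*)=0$ unless $|v|,|v_*|\leq3+r$. So (\ref{growth}) gives, for every $R>0$,
\begin{equation}
\iint_{\{r\leq R\}}|\cS_{B^*}\phi|\,df_t\,df_t\leq C\|D^2\psi\|_\infty R^{\gamma+2}(1+R)^{2a}. \label{b2}
\end{equation}
For large $r$ we treat separately the loss term and the gain term of $\cA_{B^*}\phi$. For $R\geq1$, (\ref{growth}) gives
\begin{equation}
\iint_{\{r>R\}}\Psi_h(r)|\phi(v)|\,df_t\,df_t\leq C\|\psi\|_\infty R^{a+\gamma}. \label{b3}
\end{equation}
Under $\beta_h(\theta)d\theta\,d\omega$, the point $v'$ has a density bounded by $C(hr)^{-2}$ on its sphere. This sphere meets the support of $\phi$ in a set of area at most $C_\psi h^2$. So the gain term is bounded by $C_\psi r^{\gamma-2}$. By (\ref{growth}), the pairs with $2^j\leq r\leq2^{j+1}$, $j\geq0$, contribute at most $C_\psi2^{j(2a+\gamma-2)}$. Since $a<2$, we conclude that
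\begin{equation}
\iint_{\{r>R\}}|\cA_{B^*}\phi|\,df_t\,df_t\leq C_\psi R^{a+\gamma}. \label{b4}
\end{equation}

\textbf{Step 2: compactness and tightness.} By (\ref{b1}), (\ref{b2}) and (\ref{b4}), the functions $t\mapsto\int\psi\,d\mu_k^h(t)$ are uniformly Lipschitz. A diagonal extraction gives vague limits $\mu_k(t)$ for all $k$ and $t$, of mass at most one. We have $\mu_k(0)=\delta_0$ by (\ref{datum}). We now take $\psi(y)=\chi(|y|/M)$. The gain term is non-negative, so (\ref{b1}), (\ref{b2}) and (\ref{b3}) give
$$
\int\psi\,d\mu_k(t)\geq1-C_k\left(M^{-2}R^{\gamma+2}(1+R)^{2a}+R^{a+\gamma}\right).
$$
Letting $M\to\infty$ and then $R\to\infty$, we see that $\mu_k(t)$ has mass one. In other words
\begin{equation}
\lim_{M\to\infty}\liminf_{h\to0}f_t(\cB(P_k,Mh))=m_k. \label{tight}
\end{equation}
The closed ball of center $P_k$ and radius $\lambda^k/2$ contains no other point $P_j$. So (\ref{Xlim}) follows from (\ref{atoms}) and (\ref{tight}).

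\textbf{Step 3: the equation.} Let $k\geq1$ and $\psi\in C_c^\infty$. We fix $R>\lambda^{-k}$ and we consider the pairs with $1/R<r\leq R$. For them $\cA_{B^*}\phi$ is bounded uniformly in $h$. It vanishes unless $|v-P_k|\leq Ch$ and $v_*$ is within distance $Ch$ of one of finitely many spheres of center $P_k$ and radius $\lambda^j$; here $C$ depends on $R$ and $\psi$. By (\ref{nonres}), the only atoms of the limit (\ref{atoms}) on these spheres are $P_{k-1}$ and $P_{k+1}$. By (\ref{tight}), the points $v_*$ outside $\cB(P_{k-1},Mh)\cup\cB(P_{k+1},Mh)$ therefore give a contribution which tends to $0$ when $h\to0$ and then $M\to\infty$.

Let now $v=P_k+hy$ and $v_*=P_{k+1}+hy_*$, with $y$ and $y_*$ bounded. Then
$$
r=\lambda^k+h(y-y_*)\cdot e_k+O(h^2).
$$
By (\ref{coll}), the law of $(v'-v)/h$ under $\beta_h(\theta)d\theta\,d\omega$ converges to the law of $\xi_k$. Hence, locally uniformly in $(y,y_*)$,
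$$
\cA_{B^*}\phi(v,v_*)\longrightarrow1_{\{k<n_\infty\}}\kappa_k\,\chi\big((y-y_*)\cdot e_k/\ell_k\big)E\big(\psi(y+\xi_k)-\psi(y)\big).
$$
For $v_*=P_{k-1}+hy_*$ the same holds with $k-1$ in place of $k$ on the right-hand side. The integral of $\cA_{B^*}\phi$ over $\{1/R<r\leq R\}$ thus converges, boundedly in $t$, to $m_k$ times the right-hand side of (\ref{flat}).

By (\ref{b2}) and (\ref{b4}), the other pairs contribute at most $C_\psi(R^{-\gamma-2}+R^{a+\gamma})$. We let $R\to\infty$ and obtain (\ref{flat}) for $\psi\in C_c^\infty$. The rates are bounded, so this is an identity between finite measures, and it extends to bounded Borel functions.
\end{pf}

\subsection{The chain of differential equations}

In the next lemma the constants do not depend on $\sigma$. For a limit given by Lemma \ref{limit} we define
$$
x_k(t)=\mu_k(t)(\{y:y\cdot e_{k-1}=0\}),\qquad\mbox{so that }x_k(0)=1.
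$$

\begin{lem}\label{chain}
Let $1\leq k\leq4$. The function $x_k$ is non-increasing on $[0,\Lambda]$, and it is constant if $k\geq n_\infty$. The limit in (\ref{Xlim}) differs from $x_k(t_k)$ by at most $C\sigma^{1/4}$. If $k\leq3$ and $k<n_\infty$, then almost everywhere
\begin{equation}
|\dot x_k+\Lambda^kx_kx_{k+1}|\leq C\sigma^{1/4}. \label{ode}
\end{equation}
\end{lem}

\begin{pf}
Since $\xi_j$ is orthogonal to $e_j$, in (\ref{flat}) the coordinate $y\cdot e_{k-1}$ is changed only by the jumps $\xi_k$, and the coordinate $y\cdot e_k$ only by the jumps $\xi_{k-1}$.

\textbf{The action.} The variable $\xi_k\cdot e_{k-1}$ has the law of $\frac12\lambda^ks_k\vartheta\cos\zeta$, where $\zeta$ is an independent uniform angle, $s_k=\sin\sigma$ for $k$ odd and $s_k=\cos\sigma$ for $k$ even. In both cases $\ell_{k-1}\leq C\sigma^{1/2}\lambda^ks_k$. The probability that $\cos\zeta$ belongs to an interval of length $s$ is at most $C\sqrt s$. So $\xi_k\cdot e_{k-1}$ falls in any given interval of length $4\ell_{k-1}$ with probability at most $C\sigma^{1/4}$. Since $\alpha_k^+\leq\Lambda^k$, (\ref{flat}) gives
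\begin{equation}
\mu_k(t)(\{y\cdot e_{k-1}\in I\setminus\{0\}\})\leq C\sigma^{1/4}\quad\mbox{for every interval $I$ of length }4\ell_{k-1}. \label{away}
\end{equation}
This proves the assertion on (\ref{Xlim}). The law of $\xi_k\cdot e_{k-1}$ has no atom, so (\ref{flat}) also gives
\begin{equation}
\dot x_k=-\int_{\{y\cdot e_{k-1}=0\}}\alpha_k^+(y)\,\mu_k(dy), \label{loss}
\end{equation}
and the first assertions follow.

\textbf{The reaction.} We claim that
\begin{equation}
\mu_k(t)(\{|y\cdot e_k|>\ell_k\})\leq C\sigma^{1/2}. \label{stay}
\end{equation}
If $k$ is even, the jumps $\xi_{k-1}$ are rare: we have $\alpha_k^-\leq C\sigma^{1/2}$, which gives (\ref{stay}). If $k$ is odd, they are frequent but nearly orthogonal to $e_k$: we have $\alpha_k^-\leq C\sigma^{-1/2}$, and $\xi_{k-1}\cdot e_k$ is centered and bounded by $\sigma$. We apply (\ref{flat}) to $\psi(y)=1-\chi(2y\cdot e_k/\ell_k)$. By Taylor's formula the right-hand side is at most $C\sigma^{-1/2}\sigma^2\ell_k^{-2}\leq C\sigma^{1/2}$, and (\ref{stay}) follows again.

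Let now $k\leq3$ and $k<n_\infty$. By (\ref{away}) for the index $k+1$, we have $\alpha_k^+(y)\leq\Lambda^kx_{k+1}+C\sigma^{1/4}$ for all $y$. We also have $\alpha_k^+(y)\geq\Lambda^kx_{k+1}$ when $|y\cdot e_k|\leq\ell_k$. Together with (\ref{loss}) and (\ref{stay}), this proves (\ref{ode}).
\end{pf}

\begin{pf}{\bf Proposition \ref{gate}.}

\textbf{Scaling.} Let $\Theta$ be the dilation of ratio $\lambda^2$ composed with the exchange of the first two coordinates. Then $\Theta e_k=\lambda^2e_{k+2}$ and $\Theta P_k=P_{k+2}$. Let $f$ be an $(h,L,n)$-solution with $n\geq3$, and let $\tilde f_t$ be the image of $\lambda^{-2a}f_{t/\Lambda^2}$ under $\Theta^{-1}$. Since $\lambda^{2a}\Lambda^{-2}=\lambda^{-2\gamma}$, it is a weak solution for the kernel $\lambda^{-2\gamma}B(\lambda^2r,\theta)$. So $\tilde f$ is an $(h,L+2,n-2)$-solution, and $X_k(\tilde f)=X_{k+2}(f)$. It is therefore enough to prove i) for $n\in\{1,2\}$ and ii) for $k\in\{1,2\}$.

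\textbf{Passage to the limit.} We fix $\sigma$ so small that all the terms $C\sigma^{1/4}$ below are less than $1/20$. Suppose that no value of $h$ is suitable. Then one of these four statements fails along a sequence of $(h,L,n)$-solutions with $h\to0$. We apply Lemmas \ref{limit} and \ref{chain} to this sequence.

In case i), $x_n$ is identically $1$, so $X_n(f)\to1$, which is a contradiction.

In case ii) we have $k+2\leq n_\infty$, and $x_{k+2}\geq1/2-C\sigma^{1/4}$ on $[0,t_{k+2}]=[0,\Lambda^{-k}]$. We use (\ref{ode}) for $x_{k+1}$ on this interval, and the monotonicity of $x_{k+1}$ afterwards. We obtain
$$
x_{k+1}(t)\leq\exp\left(-\tfrac12\Lambda^{k+1}\min(t,\Lambda^{-k})\right)+C\sigma^{1/4},\qquad t\leq\Lambda .
$$
It follows that $\lim X_{k+1}(f)\leq e^{-\Lambda/2}+C\sigma^{1/4}<1/4$. Using (\ref{ode}) for $x_k$, we also get
$$
\lim X_k(f)\geq1-\Lambda^k\int_0^{t_k}x_{k+1}(t)dt-C\sigma^{1/4}\geq1-\frac2\Lambda-\Lambda^2e^{-\Lambda/2}-C\sigma^{1/4}>\frac34,
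$$
because $\Lambda\geq40$. This is again a contradiction.
\end{pf}

\subsection{Dissipation at a point of maximal concentration}

We finally prove Proposition \ref{diss}. We freeze the jump rate at $w$, and we balance the error so made against the dissipation of the frozen operator. The frozen operator is handled by the following identity, a form of the exchange of directions which underlies Bobylev's formula [Bo].

\begin{lem}\label{exchange}
Let $r_w=|w-v_*|$, and let $z=r_w\tan(\theta/2)\,\tilde\omega$, where $\tilde\omega$ is uniform on the unit circle orthogonal to $w-v_*$. Then $|v'-w|$ has the same law as $\cos(\theta/2)|v-w-z|$. Consequently
$$
\int E\,G_{w,\ep}(v')\,f(dv)\leq\cos^{-4}(\theta/2)\,E\,u(w+z,\ep).
$$
\end{lem}

\begin{pf}
We may take $v_*=0$. Let $c=\cos(\theta/2)$ and $s=\sin(\theta/2)$. The squares of the two quantities are equal to $c^2|v|^2+|w|^2-2c^2v\cdot w-2csY$, with $Y=|v|\,\omega\cdot w$ for the first one and $Y=|w|\,\tilde\omega\cdot v$ for the second one. In both cases $Y$ has the law of $|v\times w|\cos\zeta$, with $\zeta$ uniform. The inequality follows from $G(cx)\leq c^{-4}G(x)$.
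\end{pf}

\begin{pf}{\bf Proposition \ref{diss}.}
We write $\phi=G_{w,\ep}=(\ep/d)^4$, where $d=(\ep^2+|v-w|^2)^{1/2}$, and $\Phi_\ep(r)=\Phi(\max(r,\ep))$. We fix $\delta>0$ with $\delta<\min(1,a+\gamma+\nu)$; note that $\delta<\nu$.

By (\ref{touch}) and $U\geq\eta\ep^b$, we have $f(\cB(x,\rho))\leq C\min(U(\rho/\ep)^b,\rho^a)$ for all $x$ and all $\rho\geq\ep$. Since $b<2$ and $a<|\gamma|$, dyadic decompositions give
\begin{equation}
\int(\ep/d)^2f(dv)\leq CU,\qquad\sup_x\int\Phi_\ep(|x-v_*|)f(dv_*)\leq C\ep^{a+\gamma}\leq C\ep^{\delta-\nu}. \label{I1}
\end{equation}
Using also the energy bound, we get in the same way
\begin{equation}
\int_{\{r_w\geq\ep\}}r_w^{\gamma+\nu-\delta}f(dv_*)\leq C\jb w^{(\gamma+\nu)_+}. \label{I2}
\end{equation}
We denote by $\cA_\beta$ and $\cS_\beta$ the operators with kernel $\beta(\theta)$. By symmetry, the quantity to be bounded is $T_1+T_2+T_3$, where
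\begin{eqnarray*}
T_1&=&\iint(\Phi(r)-\Phi_\ep(r))\,\cS_\beta\phi\;df\,df,\\
T_2&=&\iint(\Phi_\ep(r)-\Phi_\ep(r_w))\,\cA_\beta\phi\;df\,df,\\
T_3&=&\iint\Phi_\ep(r_w)\,\cA_\beta\phi\;df\,df .
\end{eqnarray*}

\textbf{Close pairs.} In $T_1$ we have $r<\ep$. By Lemma \ref{point} i), the integrand is bounded by $Cr^{\gamma+2}\ep^{-2}\phi(v)\leq C\Phi_\ep(r)\phi(v)$. So $|T_1|\leq C\ep^{\delta-\nu}U$ by (\ref{I1}).

\textbf{The freezing error.} Lemma \ref{point} ii) gives $|\cA_\beta\phi|\leq C(\ep/d)^2(1+r/d)^\nu$. By (\ref{I1}), the pairs with $r<2d$ contribute at most $C\ep^{\delta-\nu}U$ to $T_2$. If $r\geq2d$, then $\ep\leq r/2\leq r_w\leq3r/2$ and
$$
|\Phi(r)-\Phi(r_w)|\leq Cr_w^\gamma(d/r_w)^\delta .
$$
The integrand is then bounded by $C(\ep/d)^2\ep^{\delta-\nu}r_w^{\gamma+\nu-\delta}$. By (\ref{I1}) and (\ref{I2}),
$$
|T_2|\leq C\ep^{\delta-\nu}\jb w^{(\gamma+\nu)_+}U .
$$

\textbf{The frozen term.} By (\ref{touch}) we have $u(\cdot,\ep)\leq U$. So Lemma \ref{exchange} gives, for each $v_*$,
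\begin{equation}
\int\cA_\beta\phi(v,v_*)f(dv)\leq CU-\int_0^{\pi/2}E\big(U-u(w+z,\ep)\big)\beta(\theta)d\theta, \label{frozen}
\end{equation}
and the last integrand is non-negative. Let $\rho=K\ep$ with $K\geq1$ and $\rho\leq\eta$, and let $\Delta$ be the disc of center $0$ and radius $\rho$ orthogonal to $w-v_*$. Distinguishing $|x|\leq2\rho$ from $|x|>2\rho$, we see that $\int_\Delta G((x-z)/\ep)dz\leq C\ep^2G(x/\rho)$. Hence
$$
\frac1{\pi\rho^2}\int_\Delta u(w+z,\ep)dz\leq CK^{-2}u(w,\rho)\leq CK^{b-2}U .
$$
We fix $K$ so that this is at most $U/2$, and we require $\ep_1\leq\eta/K$.

Suppose that $|v_*|\leq1/\eta$ and $r_w\geq\eta$, so that $r_w$ is comparable to $\jb w$. On $\Delta$, the image of $\beta(\theta)d\theta\,d\tilde\omega$ under $z$ is bounded below by $cr_w^\nu\rho^{-2-\nu}dz$. The last integral in (\ref{frozen}) is thus at least $c\jb w^\nu\ep^{-\nu}U$. Since $f$ is $\eta$-spread, we obtain
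$$
T_3\leq C\ep^{\delta-\nu}U-c\jb w^{\gamma+\nu}\ep^{-\nu}U .
$$

\textbf{The balance.} We have proved that
$$
T_1+T_2+T_3\leq\ep^{-\nu}U\left(C\ep^\delta\jb w^{(\gamma+\nu)_+}-c\jb w^{\gamma+\nu}\right).
$$
If $\gamma+\nu\geq0$, the result follows for $\ep$ small. If $\gamma+\nu<0$, we use the moments. For every $m$ we have
$$
\eta\ep^2\leq U\leq C_m\jb w^{-m}+C\ep^4,
$$
so that $\jb w\leq C_m\ep^{-2/m}$ for $\ep$ small. Then $\jb w^{\gamma+\nu}\geq c_m\ep^{4/m}$, and it is enough to choose $m$ such that $4/m<\min(\delta,\nu-\nu')$.
\end{pf}

\section{References}

[A] L. Arkeryd: On the Boltzmann equation, Parts I and II. Arch. Rational Mech. Anal. 45, 1-34, 1972.

[B.C] V. Bally and E. Cl\'ement: Integration by parts formula and applications to equations with jumps. Probab. Theory Related Fields 151, 613-657, 2011.

[B.F] V. Bally and N. Fournier: Regularization properties of the 2D homogeneous Boltzmann equation without cutoff. Probab. Theory Related Fields 151, 659-704, 2011.

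[Bo] A.V. Bobylev: The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules. Soviet Sci. Rev. Sect. C Math. Phys. Rev. 7, 111-233, 1988.

[D.G.J] T. Dong, S. Guo and J. Ji: Uniqueness for the spatially homogeneous Boltzmann equation in critical Sobolev spaces. arXiv:2608.22579, 2026.

[F] N. Fournier: Finiteness of entropy for the homogeneous Boltzmann equation with measure initial condition. Ann. Appl. Probab. 25, 860-897, 2015.

[F.G] N. Fournier and H. Gu\'erin: On the uniqueness for the spatially homogeneous Boltzmann equation with a strong angular singularity. J. Stat. Phys. 131, 749-781, 2008.

[F.M] N. Fournier and C. Mouhot: On the well-posedness of the spatially homogeneous Boltzmann equation with a moderate angular singularity. Comm. Math. Phys. 289, 803-824, 2009.

[I.S.V] C. Imbert, L. Silvestre and C. Villani: On the monotonicity of the Fisher information for the Boltzmann equation. arXiv:2409.01183, 2024.

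[M.W.Y] Y. Morimoto, S. Wang and T. Yang: Measure valued solutions to the spatially homogeneous Boltzmann equation without angular cutoff. J. Stat. Phys. 165, 866-906, 2016.

[N] J.R. Norris: Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent. Ann. Appl. Probab. 9, 78-109, 1999.

[O] OpenAI: Nonuniqueness for the periodic hard-sphere Boltzmann equation, and: Nonuniqueness with local conservation for the hard-sphere Boltzmann equation. Preprints, github.com/openai/math, 2026.

[T] H. Tanaka: Probabilistic treatment of the Boltzmann equation of Maxwellian molecules. Z. Wahrsch. Verw. Gebiete 46, 67-105, 1978.

[Tao] T. Tao: Finite time blowup for an averaged three-dimensional Navier-Stokes equation. J. Amer. Math. Soc. 29, 601-674, 2016.

[T.V] G. Toscani and C. Villani: Probability metrics and uniqueness of the solution to the Boltzmann equation for a Maxwell gas. J. Stat. Phys. 94, 619-637, 1999.

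[V] C. Villani: On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations. Arch. Rational Mech. Anal. 143, 273-307, 1998.

[W] B. Wennberg: An example of nonuniqueness for solutions to the homogeneous Boltzmann equation. J. Stat. Phys. 95, 469-477, 1999.

[X] L. Xu: Uniqueness and propagation of chaos for the Boltzmann equation with moderately soft potentials. Ann. Appl. Probab. 28, 1136-1189, 2018.

\end{document}
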